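\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\N}{\mathbb N}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}\newcommand{\cA}{\mathcal A}
\newcommand{\ee}{\mathrm e}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Or}{\mathrm O}\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\GG}{\mathsf G}\newcommand{\kk}{\mathbf k}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Rankin-Cohen Brackets of Maass Lifts and\\ Central Values of Twisted Spinor $L$-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

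\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a fundamental discriminant not divisible by $8$. We prove that the central value of the spinor $L$-function twisted by $\chi_D$ is non-zero for all but $O_D(k^2)$ of the $\asymp k^3$ Siegel eigenforms of degree $2$, level one and even weight $k$. As an application, each genus character sum of Fourier coefficients of such a discriminant $D<0$ is non-zero for almost all eigenforms. The proof starts by showing that the cusp forms of even weight on a group of level $2$ are spanned by Rankin-Cohen brackets of two Maass lifts. It uses the $2$-adic periods of a family of K3 surfaces.
\end{abstract}

\section{Introduction and results}

Choie and Eholzer \cite{CE} constructed brackets $[F,F']_l$ which produce a Siegel modular form of degree $2$ from two given ones. It is natural to ask which forms arise in this way from the simplest inputs. In degree one the simplest inputs are Eisenstein series, and by Rankin's method the answer depends on critical values of $L$-functions. In degree two they are the Maass lifts, and the obstruction is the central value of the spinor $L$-function. Here we prove spanning theorems directly and deduce that central values do not vanish.

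For even $k$ let $\cB_k$ be an orthogonal Hecke eigenbasis of the complement of the Maass space in $S_k(\Sp(4,\Z))$, so that $|\cB_k|\sim k^3/8640$. Let $L(s,F\otimes\chi_D)$ be the spinor $L$-function twisted by the character of a fundamental discriminant $D$ (we allow $D=1$). Its centre is $s=1/2$ and its root number is $+1$. Our main result is the following.

\begin{thm}\label{main}
Let $D$ be a fundamental discriminant not divisible by $8$. Then, for even $k$,
$$\#\{F\in\cB_k:\ L(1/2,F\otimes\chi_D)=0\}=O_D(k^2).$$
For $D=1$ and $D=-4$ this set is empty.
\end{thm}

Thus $100\%$ of the central values are non-zero, and this holds simultaneously for any finite set of such twists.

Earlier results on this family are analytic. Blomer \cite{Bl} computed two moments, weighted by the square of a Fourier coefficient. He obtained a weighted proportion $\gg1/\log k$ for $D=1$, and for large $k$ the existence of a form with two prescribed non-vanishing twists. Zhao \cite{Zh} obtained a positive weighted proportion for $D=1$ under the generalised Riemann hypothesis, and Blomer and Das \cite{BD} treated the spinor and standard $L$-functions jointly. In degree one, Jin \cite{Ji} has recently proved the non-vanishing of the central value for every eigenform of level one and weight divisible by $4$, and of certain fixed twists.

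Write $F=\sum a(F;T)\ee[\mathrm{tr}\,TZ]$, where $\ee[x]=\exp(2\pi ix)$. Let $D=D_1D_2<0$ be a factorisation into fundamental discriminants and $\Lambda$ its genus character. By Furusawa and Morimoto \cite{FM}, the sum in the next statement vanishes if and only if $L(1/2,F\otimes\chi_{D_1})L(1/2,F\otimes\chi_{D_2})$ does. Hence Theorem \ref{main} implies

\begin{cor}
Let $D<0$ be a fundamental discriminant not divisible by $8$ and $\Lambda$ a genus character of its class group. Then $\sum_{T\in\mathrm{Cl}(D)}\Lambda(T)a(F;T)\ne0$ for all but $O_D(k^2)$ forms $F\in\cB_k$. For $D=-4$ there are no exceptions.
\end{cor}

We now state the spanning theorem behind these results. Put $\chi=\chi_{-4}$ and write $Z=\left(\begin{smallmatrix}\tau&z\\ z&\sigma/2\end{smallmatrix}\right)$. For $g=\sum c(x)\ee[x\tau]\in\eta^3M_{k-2}(\Gamma(2))$ consider the Maass lift
\begin{equation}\label{lift}
G_g(Z)=\sum_{\substack{n,m,l\ \rm odd\\ n,m>0}}\chi(lm)\sum_{j\mid(n,l,m)}j^{k-1}c\Big(\frac{2nm-l^2}{8j^2}\Big)\,\ee\Big[\frac{n\tau}4+\frac{lz}2+\frac{m\sigma}4\Big],
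\end{equation}
and define $G'_g$ by replacing $\chi(lm)$ with $\chi(l)$. Let $K(2)$ be the paramodular group of level $2$, let $\Gamma^+$ be its extension by $\tau\leftrightarrow\sigma$, and let $\Gamma$ be the kernel of the natural map $K(2)\to\SL(2,\mathbb F_2)^2$.

\begin{thm}\label{span}
Every cusp form of even weight for $\Gamma$ is a linear combination of brackets $[G_g,G'_h]_l$ with $l\in\{0,1\}$. Every cusp form of even weight for $\Gamma^+$ is also a linear combination of brackets $[G_g,G_h]_l$ with $l\in\{0,1\}$.
\end{thm}

The closest earlier statement is the conjecture of Raum \cite{Ra} that products of at most two Maass lifts of level one span the forms of level one and even weight. Our lifts have higher level.

The idea of the proofs is as follows. The $G_g$ are the Taylor coefficients of one modular form $\Psi$ on $\Or(2,6)$. We show that $\Psi$ is the square root of a $2$-adically integral power series. Such a root behaves modulo $2$ like an exponential, and this gives Theorem \ref{span}. Twisting by a character of odd conductor changes the generating function by a $2$-adically convergent differential operator, and such an operator kills few polynomials.

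In \S\ref{s2} we recall the form $\Psi$, and in \S\ref{s3} we determine the modular forms for $\Gamma$. Section \ref{s4} contains the integrality result, from which Theorem \ref{span} is deduced in \S\ref{s5}. Twisted generating functions are studied in \S\ref{s6}, and Theorem \ref{main} is proved in \S\ref{s7}. Some open questions are collected in \S\ref{s8}. Throughout, \emph{very general} means outside a countable union of proper analytic subsets.

\section{Jacobi theta series and their lifts}\label{s2}

Let $N=U\oplus U\oplus\langle-2\rangle^4$, with hyperbolic pairs $e_1,f_1$ and $e_2,f_2$ and roots $\alpha_0,\dots,\alpha_3$. We regard modular forms as homogeneous functions on the cone $\cD$ over the period domain of $N$, and use the section
$$f_1-(\tau\omega-\textstyle\sum z_j^2)e_1+\tau e_2+\omega f_2+\sum z_j\alpha_j .$$
Gritsenko lifted the product of four odd Jacobi theta series \cite[Theorem 5.1]{Gr}.

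\begin{thm}\label{grit}
The series
$$\Psi=\sum\chi(l_0l_1l_2l_3)\,\sigma_1(\gcd(n,m,l_0,\dots,l_3))\,\ee\big[(n\tau+\textstyle\sum l_jz_j+m\omega)/2\big],$$
taken over odd $n,m>0$ and odd $l_j$ with $\sum l_j^2=4nm$, is a modular form of weight $2$ for $\Or^+(N)$ with a character of order $2$. It vanishes only at points orthogonal to a vector of norm $-2$.
\end{thm}

Every character of $\Or^+(N)$ has $2$-power level \cite[\S1]{Wo}.

The vectors $r_1=\alpha_1+e_1$, $r_2=\alpha_2+f_2$, $r_3=\alpha_3+e_1+f_2$ are orthogonal and have norm $-2$. Their orthogonal complement $N_0$ has the basis
$$E_0=\alpha_0,\quad E_1=e_1,\quad F_1=2f_1+e_1+\alpha_1+\alpha_3,\quad E_2=2e_2+f_2+e_1+\alpha_2+\alpha_3,\quad F_2=f_2 .$$
Let $L$ be $N_0$ with the form divided by $2$. Then $L=\langle-1\rangle\oplus U\oplus U$ in this basis. Its cone $\cD_0\subset\cD$ lies over the Siegel half space, through
$$\mathbf Z=\tfrac12\big(F_1+\tau E_2+\sigma F_2+2zE_0-(\tau\sigma-2z^2)E_1\big).$$
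This identifies $\GG=\SO(L\otimes\Q)$ with $\mathrm{PGSp}(4)$, the spinor norm with the similitude $\nu$, and $\SO^+(L)$ with $\Gamma^+$ (modulo $\pm1$), see \cite{GH}. The group $\Gamma^+$ is generated by $\SL(2,\Z)^2$, the exchange $\tau\leftrightarrow\sigma$ and $z\mapsto z+1$. The last generator is trivial on $L/2L$, and $\Gamma$ is the kernel of the action on $L/2L$.

The image of $N$ in $N_0^*/N_0=L/2L$ is the plane $H=\langle E_2+F_2,\ E_1+F_1+F_2\rangle$. Its non-zero elements are glued to the three classes $(r_i+r_j)/2$. Hence an isometry of $L$ which preserves $H$ extends to $N$ by a permutation of the $r_j$. There are exactly two planes in $L/2L$ all of whose non-zero vectors have norm $2$ modulo $4$, and $H$ is one of them. They are exchanged by $\gamma_0:\sigma\mapsto\sigma+1$, which sends $F_1$ to $F_1+F_2$ and $E_2$ to $E_2-E_1$.

Let $\cK_1\subset\SO(L\otimes\hat\Z)$ be the subgroup fixing $H$ pointwise and $\cK_{-4}$ the subgroup acting trivially on $L/2L$. For $\epsilon\in\{1,-4\}$ put $\Gamma_\epsilon=\cK_\epsilon\cap\Gamma^+$. Thus $\Gamma=\Gamma_{-4}\subset\Gamma_1\subset\Gamma^+$.

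We restrict $\Psi$ to the points $\mathbf Z+\sum t_jr_j$ with $\sum t_j^2=0$. This means
$$(z_0,z_1,z_2,z_3)=\big(z,\ t_1+\tfrac12,\ t_2+\tfrac\tau2,\ t_3+\tfrac{1+\tau}2\big),\qquad \omega=\tfrac{\tau+\sigma}2+t_2+t_3 .$$
With $v=\frac12(l_1,l_2+m,l_3+m)$ and the new index $2n+l_2+l_3+m$ in place of $n$, the series becomes
\begin{equation}\label{psi}
\sum\chi(lm)(-1)^{v_2}\sigma_1(\gcd(n,m,l,2v))\,\ee\Big[\frac{n\tau}4+\frac{lz}2+\frac{m\sigma}4+v\cdot t\Big].
\end{equation}
Here $n,m>0$ and $l$ are odd, $v\in(\frac12+\Z)\times\Z^2$ and $2nm=l^2+4|v|^2$. This function is even in each $t_j$. We put $w_j=(2\pi it_j)^2$, so that $w_1+w_2+w_3=0$, and write it as
$$\Psi(Z;w)=\sum_{\alpha\in\N^2}G_\alpha(Z)\,w_1^{\alpha_1}w_2^{\alpha_2}.$$
Put $\Psi_1=\Psi$ and $\Psi_{-4}=-i\,\Psi(\gamma_0Z;w)=\sum G'_\alpha w^\alpha$.

The coefficient $P_\alpha(v)$ of $w^\alpha$ in $\prod\cosh(v_j\sqrt{w_j})$ is a spherical polynomial. Hence $g_\alpha=\sum_v(-1)^{v_2}P_\alpha(v)\ee[|v|^2\tau/2]$ lies in $\eta^3M_{2|\alpha|}(\Gamma(2))$, and $g_0=2\eta^3$. Comparing (\ref{lift}) and (\ref{psi}) gives $G_\alpha=G_{g_\alpha}$ and $G'_\alpha=G'_{g_\alpha}$. In particular
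$$\Delta:=G_0=G_0'$$
is twice the form $\Delta_2$ of Gritsenko and Nikulin \cite{GN}. This is a cusp form of weight $2$ for $\Gamma^+$ with a character, and its divisor is the orbit of $\{z=0\}$ with multiplicity one.

\begin{lem}\label{theta}
The forms $G_\alpha$, $G'_\alpha$ extend to automorphic forms $\mathbf G_\alpha$, $\mathbf G'_\alpha$ on $\GG(\A)$ which are theta lifts of cusp forms on $\Mp(2,\A)$. The group $\cK_1$ acts on the $\mathbf G_\alpha$ by one sign character, trivial at odd primes. The products $\mathbf G_\alpha\mathbf G_\beta$ are fixed by $\cK_1$, and $\cK_{-4}$ acts on the products $\mathbf G_\alpha\mathbf G'_\beta$ by $\chi\circ\nu$.
\end{lem}

\begin{proof}
Put $a=E_0+E_2+F_2$ and $b=E_0+E_1+F_1+F_2$. Let $\varphi(x)=(-1)^{(x-a/2,\,b)}$ on $a/2+L$ and $\varphi=0$ elsewhere. Since $(a,a)=(b,b)=1$ and $(a,b)=0$, the preimage of $\Gamma(2)$ in the metaplectic group acts on $\varphi$ through the multiplier of $\eta^3$. One checks this on the two standard parabolic generators and on $-1$.

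We induce $g\varphi$ to $\SL(2,\Z)$ and apply the Fourier expansion of the holomorphic theta lift \cite[Theorem 14.3]{Bo}, for the lattice $2L$ and the isotropic vector $2E_1$. The six translates of $\varphi$ are supported, two each, on the cosets of $a/2$, $b/2$ and $(a+b+E_0)/2$. Only the first coset meets $E_1^\perp$, and its two translates contribute equally. Moreover
$$\varphi\big(sE_1+\tfrac12(mE_2+nF_2-lE_0)\big)=-(-1)^s\chi(lm)\qquad(s\in\Z).$$
The sum over $s$ modulo $2$ retains the odd multiples $j$, and we obtain a non-zero multiple of (\ref{lift}). In the same way $G'_g$ belongs to $\varphi\circ\gamma_0$, that is, to the pair $\gamma_0^{-1}a=a+E_1$, $\gamma_0^{-1}b=b-F_2$.

An isometry $\kappa$ fixing $a$ and $b$ modulo $2$ multiplies $\varphi$ by $(-1)^{((\kappa a-a)/2,\,b)}$. This proves the assertions on $\cK_1$. The group $\cK_{-4}$ acts on $\mathbf G_\alpha\mathbf G'_\beta$ by a product of two such signs. This product is trivial on $\Gamma$ because $G_0=G'_0$. On the torus $E_1\mapsto uE_1$, $F_1\mapsto u^{-1}F_1$ with $u\in\hat\Z^\times$, the two signs are $1$ and $\chi(u)$. By strong approximation $\Gamma$ and this torus generate a dense subgroup of $\cK_{-4}$.
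\end{proof}

\section{Siegel modular forms of level 2}\label{s3}

Every coset of $\Gamma$ in $\Gamma^+$ contains an element preserving $\{z=0\}$. So the divisor of $\Delta$ is a single $\Gamma$-orbit. The $G_\alpha$ are odd in $z$ and have the same character on $\Gamma$ as $\Delta$. Hence $G_\alpha/\Delta$, and likewise $G'_\alpha/\Delta$, lies in $M_{2|\alpha|}(\Gamma)$. Define forms $y_j$ and $y_j'=y_j\circ\gamma_0$ of weight $2$ by
$$f(w):=\Psi(Z;w)^2/\Delta(Z)^2=1+y_1w_1+y_2w_2+y_3w_3+\cdots,\qquad y_1+y_2+y_3=0.$$

We need the first terms of (\ref{psi}). Put $p_1=\ee[\tau/2]$, $p_2=\ee[\sigma/2]$, $\xi=\ee[z]+2+\ee[-z]$ and $c_j=\cosh\sqrt{w_j}$. The terms with $n+m\le6$ give, up to order three in $p_1,p_2$,
\begin{align}\label{log}
\log(\Psi/\Delta)={}&\log\cosh(\sqrt{w_1}/2)+2(c_3-c_2)(p_1-p_2)+2(1+c_1-c_2^2-c_3^2)(p_1^2+p_2^2)\notag\\
&+\big(8(c_1-1)(c_2c_3-1)+4\xi(2c_1-1-c_2c_3)\big)p_1p_2+\cdots.
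\end{align}
In particular $\sum y_jw_j=Y_1w_1+Y_2(w_3-w_2)$, where
\begin{equation}\label{Y}
Y_1=\tfrac14+6(p_1^2+p_2^2)+12\xi p_1p_2+\cdots,\qquad Y_2=2(p_1-p_2)+\cdots.
\end{equation}
The corresponding forms $Y_1',Y_2'$ are obtained by changing the sign of $p_2$.

\begin{lem}\label{ring}
The ring of modular forms of even weight for $\Gamma$ is the polynomial ring $R_{-4}=\C[y_1,y_2,y_1',y_2']$. For even $k$, restriction to $z=0$ maps $M_k(\Gamma)$ onto $M_k(\Gamma(2))\otimes M_k(\Gamma(2))$, with kernel $\Delta^2M_{k-4}(\Gamma)$.
\end{lem}

\begin{proof}
A form of even weight is even in $z$. If it vanishes on $z=0$ it is therefore divisible by $\Delta^2$. This gives
$$\dim M_{2n}(\Gamma)\le(n+1)^2+(n-1)^2+\cdots=\binom{n+3}3 .$$
By (\ref{Y}) the forms $Y_1\pm Y_1'$ and $Y_2\pm Y_2'$ begin with $\frac12$, $24\xi p_1p_2$, $4p_1$ and $-4p_2$. So their monomials of degree $n$ are linearly independent, and equality holds throughout.
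\end{proof}

\section{K3 surfaces and their 2-adic periods}\label{s4}

For a triple with sum zero put $Q(w)=w_1^2-w_2w_3$ and $C(w)=w_1w_2w_3$. Both are symmetric. Write $Q'=Q(y')$ and $C'=C(y')$. The aim of this section is

\begin{prop}\label{int}
The series $f(w)$ has coefficients in $\Z_{(2)}[y_1,y_2,Q',C']$. Its part which is linear in these four variables is
$$\sum y_jw_j-\tfrac13Q'Q(w)-\tfrac15C'C(w).$$
The group $\Gamma_1$ fixes the $y_j$ and induces all permutations of the $y'_j$. Its ring of modular forms of even weight is therefore $R_1=\C[y_1,y_2,Q',C']$.
\end{prop}

We use the elliptic surfaces
$$Y^2=X\big(X^2+a(\lambda)X+b(\lambda)\big),\qquad a=\lambda^3+a_4\lambda+a_6,\quad b=b_4\lambda^4+b_6\lambda^3+\dots+b_{12},$$
with the form $\Omega=dX\,d\lambda/Y$. The general one is a K3 surface with fibres $I_4^*+4I_2+6I_1$ and transcendental lattice $N$. We call its Picard lattice $P$. The following is due to Clingher, Malmendier and Williams (\cite[Theorem 1.2]{CM}, \cite[Theorem 1.2]{CMW}).

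\begin{thm}
The periods of $\Omega$ identify the open set of $\C^7$ over which the surface has only rational double points with $\Or^+(N)\backslash\cD$. The coefficients $a_j,b_j$ are modular forms of weight $j$, and they freely generate the ring of modular forms for $\Or^+(N)$.
\end{thm}

We are free to multiply the periods by a constant. Put $a=2B-A$ and $b=B(B-A)+W$, where
$$A=\lambda^3+A_4\lambda+A_6,\qquad B=\lambda^3+B_4\lambda+B_6,\qquad\deg W\le2 .$$
These are new coordinates on $\C^7$, with $a^2-4b=A^2-4W$ and $b_4=B_4-A_4$. After a shift of $X$ the surface is
$$Y^2=\Pi(X,\lambda):=(X-B)(X^2-AX+W).$$

\begin{lem}\label{stratum}
The form $b_4$ is a multiple of $\Psi^2$. The cone $\cD_0$ maps dominantly to $\{W=0\}$, and $B=A\circ\gamma_0$ on $\cD_0$.
\end{lem}

\begin{proof}
We have $\Psi^2=ca_4+c'b_4$. Where $\Psi$ vanishes, the surface has an algebraic class of norm $-2$ orthogonal to $P$, and so an additional fibre component. For $c\neq0$ this is false at a general point of the hyperplane $ca_4+c'b_4=0$. Hence $c=0$.

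At a very general point of $\cD_0$ we have $b_4\ne0$, and the algebraic classes in $N$ form the lattice $\langle r_1,r_2,r_3\rangle$. We claim that $b$ has simple roots there. A general point of the irreducible hypersurface $\mathrm{disc}(b)=0$ has a fibre $I_4$. This gives an algebraic class $v\in N$ of norm $-4$ with $v/2\in N^*$. The existence of such a class is a closed condition, and no $\pm r_i\pm r_j$ is of this kind. The claim follows. So the fibres over $\infty$ and over the roots of $b$ have their components in $P$. The other singular fibres are of type $I_m$ over the $m$-fold roots of $A^2-4W$, and their root lattices add up to $\langle r_1,r_2,r_3\rangle$. Hence $A^2-4W$ has three double roots, and $W=0$. Dominance follows by counting dimensions.

For $W=0$ the surface and $\Omega$ are symmetric in $A$ and $B$. The very general such surface has transcendental lattice $N_0$. By countability there is one $\gamma\in\Gamma^+$ with $B=A\circ\gamma$. Elements preserving $H$ extend to $N$ and so fix $A$. Since $A\ne B$, the element $\gamma$ moves $H$. Then $\gamma\gamma_0^{-1}$ preserves $H$, and $B=A\circ\gamma_0$.
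\end{proof}

The differential operators in the seven parameters which kill the de Rham class of $\Omega$ form the \emph{Picard-Fuchs system}. It is defined over $\Q$ and has rank $8$. Its complex solutions are the linear forms on $N\otimes\C$. We now solve it $2$-adically.

Fix a very general point of $\cD_0$. Let $\rho_1,\rho_2,\rho_3$ be the roots of $A$ there, and give $\kk=\Q(\rho_1,\rho_2,B_4,B_6)$ the $2$-adic Gauss valuation. Let $\cO$ be a complete discrete valuation ring extending this valuation, with maximal ideal $\mathfrak m$ and separably closed residue field. Let $\delta$ denote the increments of the seven parameters, and regard $\Pi$ as a polynomial over $\cO[[\delta]]$.

\begin{lem}\label{periods}
\begin{enumerate}
\item[(a)] Modulo $(\mathfrak m,\delta)$ the polynomial $\Pi$ has twelve critical points, all non-degenerate. Let $V_j$ and $h_j$ in $\cO[[\delta]]$ be the values of $\Pi$ and of $\Pi_{X\lambda}^2-\Pi_{XX}\Pi_{\lambda\lambda}$ at their lifts. Then $V_1,V_2,V_3$ vanish at $\delta=0$, the values $V_4,\dots,V_8$ are units, and $V_9=\dots=V_{12}=0$.
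\item[(b)] For $j\le8$ the Picard-Fuchs system has a solution $T_j\in V_j^{1/2}\cO[[\delta]]^\times$ whose square $\varpi_j$ is congruent to $V_j/h_j$ modulo $4V_j^2$.
\item[(c)] The series $\varpi_1,\varpi_2$ and $\varpi_j-\varpi_j(0)$, $4\le j\le8$, are formal coordinates over $\cO$. Where the last five vanish one has $d\log b_4\equiv\sum_{j\le3}\rho_j\,d\varpi_j$ modulo $(\mathfrak m,\delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We compute in characteristic $2$ at $\delta=0$, and write a dot for $d/d\lambda$. Then $\dot A+\dot B=b_4$, and
$$\Pi_X=X^2+AB,\qquad\Pi_\lambda=b_4X(X+S),\qquad\Pi_{X\lambda}=b_4S,$$
where $S=(AB)^{\textstyle\cdot}/b_4$ has degree $2$. There are six critical points with $X=0=AB$, and six with $X=S$ and $S^2=AB$. Since $AB$ is separable, it is prime to $S$. So $S^2+AB$ is separable and all twelve points are non-degenerate. We number the points $(0,\rho_j)$ by $1,2,3$. The four points with $X=B$ and $b=0$ lift to nodes of the curve $\Pi=0$ and are numbered $9,\dots,12$. The remaining five have $X=S$, distinct values of $\lambda$, and $X\ne0,A,B$.

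(b) We use the classical series for the period of a vanishing cycle. It converges $2$-adically even when the critical value is a unit. By the Morse lemma over $\cO[[\delta]]$ we can write $\Pi=V+\xi_1\xi_2$ in formal coordinates at the critical point. For $s\in\frac12+\Z$ and bounded coefficients $J_{mn}$ put
$$I\Big(\Pi^s\sum J_{mn}\xi_1^m\xi_2^n\,d\xi_1d\xi_2\Big)=\sum_mJ_{mm}\,\beta_{m,s}V^{m+s+1},\qquad\beta_{m,s}=\frac{(-1)^mm!}{(s+1)\cdots(s+m+1)} .$$
The sum converges because $2^{m+1}$ divides $\beta_{m,s}$. One has
$$\beta_{m,s-1}+\beta_{m+1,s-1}=\beta_{m,s},\quad (m+1)\beta_{m,s}+s\beta_{m+1,s-1}=0,\quad(m+s+1)\beta_{m,s}=s\beta_{m,s-1}.$$
These identities show in turn that $I$ is well defined, that it kills exact forms, and that it commutes with derivatives in $\delta$ at fixed $\xi_1,\xi_2$. Derivatives at fixed $X,\lambda$ differ from these by exact forms. An operator of the Picard-Fuchs system takes $\Omega$ to an exact form on the affine surface $\Pi\neq0$. Therefore $T=I(\Omega)/2$ is a solution. We have $T/V^{1/2}\equiv J_{00}$ modulo $2V$, and $J_{00}^2=1/h$. This proves (b).

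(c) We compute again modulo $(\mathfrak m,\delta)$. The series $h_j$ is a square modulo $2$. Hence $d\varpi_j$ is the variation of $\Pi$ at the $j$-th critical point divided by $h_j$. For $4\le j\le8$ this variation is
$$(X+B)(A\,\delta B+S\,\delta A+\delta W).$$
The second factor is a polynomial in $\lambda$ of degree at most $4$. It vanishes at the five points only if it vanishes identically. In that case the linear polynomial $\delta A$ is arbitrary and determines $\delta B$ and $\delta W$ by division by $A$, with $\delta B_4=0$. On this plane we find, for $j\le3$,
$$d\varpi_j=\frac{B\,\delta W}{(\dot AB)^2}(\rho_j)=\frac{\delta A(\rho_j)}{b_4\dot A(\rho_j)} .$$
So $d\varpi_1,d\varpi_2$ are independent, and Lagrange's formula gives $\sum\rho_jd\varpi_j=\delta A_4/b_4=d\log b_4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{int}]
The stabiliser of our point in $\Or^+(N)$ is generated by the reflections in the $r_j$. Hence the solutions in $\C[[\delta]]$ are the linear forms on $N_0\otimes\C$. Let $J$ be the ideal generated by $s-s(0)$ for all power series solutions $s$. Then $\C[[\delta]]/J=\C[[w_1,w_2]]$, and by Lemma \ref{stratum} the image of $b_4/b_4(0)$ is $f(w)$.

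Solutions in power series, or in $V_j^{1/2}$ times power series ($j\le3$), are defined by linear equations over $\kk$. So these spaces and the ideal $J$ are defined over $\kk$. Over $\C$, a solution of the second kind is a non-trivial eigenvector of the reflections, hence a multiple of one $t_i$. It follows that $\varpi_1,\varpi_2,\varpi_3$ lie in $\kk[[\delta]]$ and, after renumbering, $\varpi_j=\kappa_jw_j$ with $\kappa_j\in\C^\times$. The congruence $V_j/h_j\equiv\kappa_jw_j$ modulo $V_j^2$ is between convergent series. So $\kappa_j$ is the same at all nearby very general points.

The relation $\sum\varpi_j/\kappa_j\in J$ shows that the ratios $\kappa_i/\kappa_j$ are given by elements of $\kk$. Being constant, they are rational. The permutations of the $\rho_j$ preserve $J$ and permute the $\varpi_j$. Hence all $\kappa_j$ are equal to one constant $\kappa$.

Over the fraction field of $\cO$, the ideal $J$ contains $\varpi_j-\varpi_j(0)$ for $4\le j\le8$. By Lemma \ref{periods}(c) and a comparison of dimensions it is generated by them. Thus $f$, as a series in $\varpi_1,\varpi_2$, has coefficients in the valuation ring of $\kk$. It is invariant under simultaneous permutations of the $\rho_j$ and the $\varpi_j$.

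In particular the $y_j/\kappa$ are distinct elements of $\kk$ which are permuted like the $\rho_j$. So the $\rho_j$ are rational in the $y_j$ and the coefficients of $A$ and $B$. They are integral over $R_{-4}$ and have weight $2$, so they are linear forms in $y,y'$. The same holds for the roots $\rho'_j$ of $B=A\circ\gamma_0$. By dominance $R_{-4}=\C[\rho,\rho']$. Hence the coefficients of $f$ in $\varpi_1,\varpi_2$ lie in $\Z_{(2)}[\rho_1,\rho_2,B_4,B_6]$. By symmetry $y_j/\kappa=c\rho_j$ with $c\in\Z_{(2)}$, and $c$ is a unit by Lemma \ref{periods}(c). We now rescale the periods so that $\rho_j=y_j$. Then $B=\prod(\lambda-y'_j)$ and $\kappa=1/c$. This proves integrality.

To find the linear part, put $p_1=p_2=p$ and $\xi=-1$ in (\ref{log}) and (\ref{Y}). Then $y$ is constant modulo $p^3$, with $\sum y_jw_j=w_1/4$. We have
$$Q'=\tfrac13Y_1'^2+Y_2'^2,\qquad C'=\tfrac2{27}Y_1'^3-\tfrac23Y_1'Y_2'^2,$$
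and these change by $20p^2$ and $-\frac73p^2$. The coefficient of $p^2$ in (\ref{log}) is
$$-\tfrac{10}3Q(w)+\tfrac7{30}C(w)+\tfrac16w_1Q(w)+O(w^4).$$
By weight and symmetry, the terms of $\log(\Psi/\Delta)$ of degree at most $3$ in $w$ which involve $Q'$ or $C'$ are multiples of $Q'Q(w)$, of $C'C(w)$ and of $Q'Q(w)\sum y_jw_j$. So the first two have coefficients $-\frac16$ and $-\frac1{10}$. Doubling them gives the stated linear part.

Finally, $\Gamma_1$ extends to $N$ fixing the $r_j$, so it fixes the $y_j$ and $B$. Conversely, two very general points of $\cD_0$ with the same $y$ and $B$ differ by an element of $\Or^+(N)$. It permutes the $\pm r_j$ as it permutes the $y_j$, that is, trivially. So up to sign it acts on $L$ by an element of $\Gamma_1$. Hence $\Gamma_1$ induces every permutation of the $y_j'$.
\end{proof}

\section{A proof of Theorem \ref{span} using generating functions}\label{s5}

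Fix $\epsilon\in\{1,-4\}$. Let $x=(x_1,\dots,x_4)$ be the generators of $R_\epsilon$ named above, graded by half the weight. Let $u=(w_1,w_2,w'_1,w'_2)$, and consider
$$\Theta=\Psi(Z;w)\,\Psi_\epsilon(Z;w')/\Delta^2,\qquad\Phi=\Theta^2 .$$
By Proposition \ref{int} we have $\Phi\in\Z_{(2)}[u][[x]]$. The coefficient of a monomial of degree $n$ in $x$ is homogeneous of degree $n$ in $u$. Write $\Phi=1+\sum\phi_j(u)x_j+O(x^2)$.

\begin{lem}\label{exp}
The Jacobian $\det(\partial\phi_i/\partial u_j)$ is non-zero modulo $2$. The coefficients in $\Theta$ of the monomials $x^\alpha$ are linearly independent polynomials in $u$. Equivalently, the coefficients of the monomials in $u$ span $R_\epsilon$.
\end{lem}

\begin{proof}
For $\epsilon=-4$ the $\phi_j$ are congruent to $w_2,w_1,w_2',w_1'$. For $\epsilon=1$ put $s=w+w'$. Then the $\phi_j$ are congruent to $s_2$, $s_1$, $Q(w)+Q(w')$ and $C(w)+C(w')$. At fixed $s$, the last two have the gradients $(s_2,s_1)$ and $(s_2^2,s_1^2)$ modulo $2$. This proves the first assertion. In particular the $\phi_j$ are algebraically independent modulo $2$.

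Put $x=2\tilde x$, so that $\Phi=1+2\sum\phi_j\tilde x_j+4\Phi_2$ with $\Phi_2$ integral. The binomial series gives
$$\Theta=\sum_{m\ge0}o_m\,\frac{(\sum\phi_j\tilde x_j+2\Phi_2)^m}{m!}$$
with odd integers $o_m$. Since $2^i/i!\in2\Z_{(2)}$ for $i>0$, the coefficient of $\tilde x^\alpha/\alpha!$ is integral and congruent to $\phi^\alpha$ modulo $2$. These polynomials are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{span}]
Let $G$ and $\tilde G$ run over the coefficients of $\Psi$ and $\Psi_\epsilon$. We show that their brackets of order $0$ and $1$ span the cusp forms of even weight for $\Gamma_\epsilon$. By Lemma \ref{exp} the products $G\tilde G$ span $\Delta^2R_\epsilon$.

Both forms vanish on $z=0$. If their weights are $k_1$ and $k_2$, the formula of \cite[Theorem 1.2]{CE} therefore gives
$$[G,\tilde G]_1\big|_{z=0}=-2(k_1-\tfrac12)(k_2-\tfrac12)\,\partial_zG\,\partial_z\tilde G\big|_{z=0}.$$
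Thus $[\Delta,\Delta]_1$ restricts to a non-zero cusp form of weight $6$ for $\Gamma(2)^2$, that is, to a multiple of $\eta(\tau)^{12}\eta(\sigma)^{12}$. Moreover $[G,\tilde G]_1$ agrees on $z=0$ with a non-zero multiple of $[\Delta,\Delta]_1G\tilde G/\Delta^2$.

Let $F$ be a cusp form of even weight for $\Gamma_\epsilon$. The cusp forms for $\Gamma(2)$ are the multiples of $\eta^{12}$. So by Lemma \ref{ring} we can write $F=[\Delta,\Delta]_1P_1+\Delta^2P_2$ with $P_i\in R_{-4}$. Averaging over $\Gamma_\epsilon/\Gamma$, we may take $P_i\in R_\epsilon$. By Lemma \ref{exp} applied to $P_1$, some combination of brackets $[G,\tilde G]_1$ agrees with $F$ on $z=0$. The difference lies in $\Delta^2R_\epsilon$.
\end{proof}

\section{Twisted generating functions}\label{s6}

Write $D=\epsilon d$ with $\epsilon\in\{1,-4\}$ and $d$ an odd fundamental discriminant. Let $\omega_D$ be the character of $\cK_\epsilon$ which is $\chi_\epsilon\circ\nu$ at $2$, is $\chi_d\circ\nu$ at the primes dividing $d$, and is trivial elsewhere. Elements of $\GG(\Q)$ act on $N\otimes\Q$ fixing the $r_j$.

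We need three lemmata. The first constructs a twisted generating function, the second compares it with $\Theta$, and the third shows that little is lost in this comparison.

\begin{lem}\label{twist}
There are finitely many $C_i\in\C$ and $\gamma_i,\gamma_i'\in\Sp(4,\Q)$, as close to $1$ in $\Sp(4,\Q_2)$ as we wish, such that
$$\Theta_D=\sum_iC_i\,(\Psi\circ\gamma_i)(Z;w)\,(\Psi_\epsilon\circ\gamma'_i)(Z;w')$$
is not identically zero and has the following property. Each coefficient of $\Theta_D$ extends to a function on $\GG(\A)$ which is a sum of products of two theta lifts from $\Mp(2,\A)$, and on which $\cK_\epsilon$ acts by $\omega_D$.
\end{lem}

\begin{proof}
For $d=1$ take $\Theta_D=\Psi\Psi_\epsilon$. Otherwise let $\GG_d=\prod_{\ell\mid d}\GG(\Q_\ell)$, let $K_d$ be its standard maximal compact subgroup, and let $\GG_d^1$ be the image of the symplectic group. Let $\pi$ be the representation of $\GG_d$ generated by $v_0=\mathbf G_{(1,0)}$. The form $\mathbf G'_{(1,0)}$ is a multiple of a translate of $v_0$ at the prime $2$, so it generates a copy of $\pi$.

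The representation $\pi$ is a finite sum of distinct irreducible spherical representations. They are lifts of cusp forms of weight $7/2$, so their Satake parameters are $\ell^{\pm1/2},\alpha^{\pm1}$ with $|\alpha|=1$. No twist of such a representation by a non-trivial quadratic character is again of this type. So the summands remain irreducible and distinct on $\GG_d^1$. The map from $\pi$ to classical forms has a kernel stable under $\GG^1_d$, by strong approximation, and it kills no spherical vector. Hence it is injective.

Next we show that $\pi\otimes\pi$ contains the character $\chi_d\circ\nu$ of $K_d$. Let $K_d(d)$ be the principal congruence subgroup of level $|d|$. Put $J_d=t^{-1}K_d(d)t$, where $t=\mathrm{diag}(1,d,1,d^{-1})$. Then $J_d\cap K_d$ is normal in $J_d$, and the quotient is represented by the translations $\sigma\mapsto\sigma+4j/d$. The terms of $G_{(1,0)}$ with $m\equiv1$ modulo $d$ therefore give a non-zero eigenvector of $J_d$. Applying $t$ we get an eigenvector of $K_d(d)$. At each $\ell\mid d$, its character is given by a symmetric tensor $\zeta\otimes\zeta$ of rank one over $\mathbb F_\ell$. An element $g$ sends this tensor to $\nu(g)^{-1}g\zeta\otimes g\zeta$, so $\chi_d\circ\nu$ is trivial on its stabiliser. By Clifford theory, an irreducible representation $\varrho\subset\pi$ of $K_d$ containing this character is induced from the stabiliser. Hence $\varrho\cong\varrho\otimes(\chi_d\circ\nu)$. Irreducible representations of $\GG(\Q_\ell)$ are self-dual, so $\pi$ also contains the dual of $\varrho$. This proves the claim.

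The free vector space on $\GG_d^1K_d/K_d$ maps onto $\pi$. We lift our eigenvector to an eigenvector $\sum C_i\,g_iK_d\otimes g_i'K_d$ in its tensor square. By strong approximation choose $\gamma_i\in\Sp(4,\Q)$ with $\gamma_ig_i\in K_d$, integral at the other odd primes and close to $1$ at $2$. Choose $\gamma'_i$ in the same way. By Lemma \ref{theta}, the resulting $\Theta_D$ has the required property. By the injectivity proved above, $\sum C_i(\Psi\circ\gamma_i)\otimes(\Psi_\epsilon\circ\gamma_i')$ is a non-zero tensor of modular forms on $\cD$.

It remains to show that, for very general $Z$, no non-zero modular form on $\cD$ vanishes on the quadric cone $\{\mathbf Z+\sum t_jr_j:\sum t_j^2=0\}$. By the Ax-Lindemann theorem \cite{KUY}, the Zariski closure of the image of an irreducible algebraic subset of the period domain in a modular variety is weakly special. For our cone it is thus the image of the orbit of $Z$ under a connected $\Q$-subgroup which is normalised by the Mumford-Tate group of $Z$, hence by $\GG$. The tangent space of this orbit contains the three directions $r_j$. So the Lie algebra of the subgroup contains $N_0\otimes\langle r_1,r_2,r_3\rangle$, which generates $\mathfrak{so}(N\otimes\Q)$. The image of the cone is therefore Zariski dense.
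\end{proof}

The coefficients of $\Theta_D$ are cusp forms for $\Gamma$ on which $\Gamma_\epsilon$ acts by one character. By Proposition \ref{int} the forms with this character make up a module $\Xi R_\epsilon$, where $\Xi$ is $1$ or $\prod_{i<j}(y_i'-y_j')$. We can therefore write
\begin{equation}\label{m}
\Theta_D=\Xi\cdot M\cdot\Theta,\qquad 0\neq M\in\C[u][[x]].
\end{equation}

\begin{lem}\label{bounded}
For a suitable extension of the $2$-adic absolute value to $\C$, the coefficients of $M$ are bounded.
\end{lem}

\begin{proof}
The coefficients of $M$ generate a countable field $E$. Take a very general point of $\cD_0$ and a triple $w^0$ with sum zero such that $y_1,y_2,y'_1,y'_2,w^0_1,w_2^0$ are algebraically independent over $E$. Extend the $2$-adic absolute value to $E$, then by the Gauss norm in these six numbers, and then to $\C$. It suffices to show that each $(\Psi\circ\gamma_i)/\Psi$ has bounded Taylor coefficients on the line $w=s^2w^0$ over our point. The quotients for $\Psi_{-4}$ are of the same form at the point $\gamma_0Z$, where $y$ and $y'$ are exchanged.

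The character of $\Psi$ has order $2$ and $2$-power level, and $\gamma_i$ is close to $1$ at $2$. So $\Upsilon=\Psi\cdot(\Psi\circ\gamma_i)$ is a modular form \emph{without character} for the principal congruence subgroup of $\Or^+(N)$ of some \emph{odd} level $n$. Since $f$ is an integral unit, it is enough to bound $\Upsilon$.

We take the ring $\cO$ of \S\ref{s4} inside the completion of $\C$, containing $w^0$, and enlarge it finitely when necessary. Our line is given by $\varpi_j=\kappa w_j^0s^2$ for $j\le3$ and $\varpi_j=\varpi_j(0)$ for $4\le j\le8$. By Lemma \ref{periods} it defines a Weierstrass surface over $\cO[[s]]$, and each $V_j$ is a square $v_j^2$ in $\cO[[s]]$. We claim that this surface has a simultaneous resolution.

The special fibre has twelve singular points at finite distance. There the equation is $(Y-v_j)(Y+v_j)=\xi_1\xi_2$, and blowing up the ideal $(\xi_1,Y-v_j)$ resolves the family. The only other singular point lies over $r=1/\lambda=0$. There the equation is $Y^2=X(X+ru_1)(X+r^3u_2)$ with units $u_i$, because $b_4$ is a unit. Take $X+ru_1$ as the new $r$, and rescale $X$ and $r$ by units, which requires only seventh roots. The equation becomes $Y^2=X^2r+Xr^4$. This is a family of rational double points independent of $s$, and it has a simultaneous resolution after a finite extension of $\cO$ \cite{Ar}. The local resolutions patch to a smooth proper algebraic space over $\cO[[s]]$.

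The ring $\cO[[s]]$ is strictly henselian and $n$ is odd. By smooth and proper base change, $H^2(\,\cdot\,,\Z/n)$ is constant on this family. So the cover of the parameter space which trivialises the local system $N/nN$ splits completely over the fraction field of $\cO[[s]]$. This cover is defined over $\Q$. On one of its complex components, $\Upsilon$ is a $\C$-linear combination of functions which are defined over $\Q$ and integral over $\Q[a_j,b_j]$. On our line these functions lie in the normal ring $\cO[[s]][1/2]$. Hence $\Upsilon$ has bounded coefficients.
\end{proof}

The last lemma is elementary. Bounds of this kind for $p$-adically completed algebras of operators occur in the work of Ardakov and Wadsley \cite{AW} and of Fu \cite{Fu}.

\begin{lem}\label{few}
The linear forms $\mu$ on the part of degree $n$ of $R_\epsilon$ which satisfy $\mu(M\Theta)=0$ form a space of dimension $O(n^2)$. (We extend $\mu$ by zero in the other degrees.)
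\end{lem}

\begin{proof}
Let $\cA$ be the completion of $\C(u)$ for the Gauss norm and $\cA^\circ$ its valuation ring. By Lemma \ref{bounded} we may assume $M\in\cA^\circ[[x]]$. By Lemma \ref{exp} the commuting derivations $\partial_j=\partial/\partial\phi_j$ preserve $\cA^\circ$. The series $(2\partial)^\alpha\Theta/\Theta$ are integral, lie in $(2,x)^{|\alpha|}$, and are congruent to $\prod(\partial_j\Phi/\Phi)^{\alpha_j}$ modulo $2$. Moreover $\partial_j\Phi/\Phi=x_j+O(x^2)$. By successive approximation modulo powers of $2$ we obtain
$$M\Theta=\mathcal P\Theta,\qquad\mathcal P=\sum_\alpha m_\alpha(2\partial)^\alpha\neq0,\qquad m_\alpha\in\cA^\circ .$$
The function $q=\mu(\Theta)$ is a homogeneous polynomial of degree $n$ in $u$. It determines $\mu$ by Lemma \ref{exp}, and $\mathcal Pq=0$.

Put $v_i=u_{i+1}/u_1$ for $i=1,2,3$, and let $\theta$ be the Euler operator. Then $\mathcal P=\sum_{\beta\in\N^3}P_\beta(\theta)\,\partial_v^\beta$, where the $P_\beta$ tend to zero in the Tate algebra $\cA\langle\theta\rangle$. This algebra is a principal ideal domain. We divide the $P_\beta$ by their greatest common divisor, which excludes only finitely many $n$. Then finitely many $P_\beta$ generate the unit ideal, and $\max_\beta|P_\beta(n)|$ is bounded below independently of $n$. So this maximum is attained only in a fixed finite set of indices. Let $\beta_0$ be the largest index attaining it, in a graded monomial order.

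The polynomial $\tilde q=q/u_1^n$ in $v$ is killed by the operators $\partial_v^\gamma\circ\sum P_\beta(n)\partial_v^\beta$ for all $\gamma\in\N^3$. Each of them gives a linear relation over $\cA$ for the vector $(\partial_v^\beta\tilde q)_{|\beta|\le n}$. In it the coefficient at $\beta_0+\gamma$ has maximal norm, and all later coefficients have smaller norm.

Take any non-zero vector over $\cA$ satisfying these relations, and the first index at which its norm is maximal. This index cannot be of the form $\beta_0+\gamma$, for then the relation for $\gamma$ would have a single largest term. So such a vector is determined by its entries outside $\beta_0+\N^3$, and there are $O(n^2)$ of these. Finally, by Taylor's formula, polynomials which are independent over $\C$ give vectors which are independent over $\cA$.
\end{proof}

\section{A proof of Theorem \ref{main} using theta lifts}\label{s7}

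We use the following consequence of the Rallis inner product formula, due to Yamana \cite{Ya} (see also \cite[\S1]{GQT}).

\begin{thm}\label{yamana}
Let $\pi$ be an irreducible cuspidal representation of the adelic orthogonal group of $L\otimes\Q$. If its theta lift to $\Mp(2,\A)$ is zero and its theta lift to $\Mp(4,\A)$ is non-zero, then the complete standard $L$-function of $\pi$ does not vanish at $s=1/2$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F\in\cB_k$ and let $\pi_F$ be its representation of $\GG(\A)$. It is tempered at every place, by \cite{We} at the finite ones. In particular $\pi_{F,2}\otimes\chi_d$ is a full unramified principal series. It therefore has a non-zero vector fixed by the compact group $\SO(L\otimes\Z_2)$. Together with the spherical vectors at odd primes and the holomorphic vector at infinity, this gives a vector $\mathbf F^*\in\pi_F\otimes\chi_D$ on which $\cK_\epsilon$ acts by $\omega_D$. The corresponding classical cusp form $F^*$ has weight $k$ and lies in $\Xi R_\epsilon$. The forms $F^*$ are non-zero and mutually orthogonal.

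Let $\mathbf H$ be a sum of products of two theta lifts from $\Mp(2,\A)$, holomorphic of weight $k$, on which $\cK_\epsilon$ acts by $\omega_D$. Suppose that its classical form is not orthogonal to $F^*$. Since $\GG(\A)=\GG(\Q)\GG(\R)^+\cK_\epsilon$, the adelic inner product of $\mathbf H$ and $\mathbf F^*$ is then non-zero. A product of two theta kernels for $\Mp(2)$ is the restriction of a theta kernel for $\Mp(4)$. By this standard seesaw argument, some extension of $\pi_F\otimes\chi_D$ to the full orthogonal group has a non-zero lift to $\Mp(4,\A)$. Its lift to $\Mp(2,\A)$ is zero, since otherwise $p^{1/2}$ would be a Satake parameter for almost all $p$. By temperedness the local $L$-factors are finite at $1/2$. So Theorem \ref{yamana} gives $L(1/2,F\otimes\chi_D)\ne0$.

Now suppose that this value is zero. By Lemma \ref{twist}, $F^*$ is then orthogonal to all coefficients of $\Theta_D$ of weight $k$. By (\ref{m}), the linear form $\mu_F:P\mapsto\langle\Xi P,F^*\rangle$ kills $M\Theta$. The forms $\mu_F$ are linearly independent. By Lemma \ref{few} their number is $O_D(k^2)$.

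Finally let $D=\epsilon$. The brackets used in \S\ref{s5} correspond to sums of products of Lie derivatives of theta lifts, and such derivatives are again theta lifts. By Lemma \ref{theta}, $\cK_\epsilon$ acts on them by $\omega_D$. They span all cusp forms of weight $k$ for $\Gamma_\epsilon$, so one of them is not orthogonal to $F^*$. Hence $L(1/2,F\otimes\chi_D)\neq0$ for every $F\in\cB_k$.
\end{proof}

\section{Concluding remarks and open questions}\label{s8}

\begin{enumerate}
\item We have not treated discriminants divisible by $8$. The odd part of $D$ is harmless because covers of odd level split on our $2$-adic disc. The characters of conductor $8$ would need a new generating function in place of $\Theta$.
\item How does the constant in Theorem \ref{main} depend on $D$? Are there infinitely many $D$ without any exceptions? Our method gives no lower bound for the central values.
\item For eigenforms of odd level the operator $\mathcal P$ would be replaced by a matrix of operators. One would then have to determine its rank, whereas here it was enough to know that $\mathcal P\ne0$. The same difficulty arises for vector-valued forms.
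\item Is there an analogue of Theorem \ref{span} for $\Or(2,2n-1)$, with brackets of $n$ lifts? It would bear on central values of $L$-functions of degree $2n$.
\end{enumerate}

\end{document}
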